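\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\dZ}[1]{\left\|#1\right\|_{\Z}}

\title[Balls with Diophantine centres]{Counting $\mathrm{SL}_n(\Z)$ matrices in balls with Diophantine centres}
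\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $z,w\in\SL_n(\R)$, let $N(T;z,w)$ be the number of $\gamma\in\SL_n(\Z)$ for which $z^{-1}\gamma w$ has Frobenius norm at most $T$. For all sufficiently large $n$, we prove that
\[
N(T;z,w)=c_nT^{n(n-1)}+O\bigl(T^{n(n-2)+\Theta+\eps}\bigr)
\]
for every $w$, provided that $z$ satisfies a Diophantine condition. Here $\Theta\le1$ is the supremum of the real parts of the zeros of the Riemann zeta function. The condition holds for almost all $z$ and for a dense family of explicit algebraic matrices. We also show that the exponent is exact at almost every point of the diagonal $z=w$. At explicit centres, and on the diagonal, the best previous pointwise bound, due to V.~Blomer and C.~Lutsko (2024), saves less than $T^2$. The proof combines spectral theory for low frequencies with a Weyl inequality over $\SL_n(\Z)$ for high frequencies.
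\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and set-up}
Let
\[
G=\SL_n(\R),\qquad \Gamma=\SL_n(\Z),\qquad d=n(n-1),
\]
and let $\|g\|^2=\tr(g^\top g)$. For $z,w\in G$, put
\[
N(T;z,w)=\#\{\gamma\in\Gamma:~\|z^{-1}\gamma w\|\le T\}.
\]
Duke, Rudnick and Sarnak~\cite{DRS} have shown that, with an explicit $c_n>0$, the remainder
\[
E(T;z,w)=N(T;z,w)-c_nT^d
\]
satisfies
\begin{equation}\label{eq:saving}
E(T;z,w)\ll T^{d-\delta_n+\eps}
\end{equation}
with $\delta_n=1/(n+1)$. Gorodnik, Nevo and Yehoshua~\cite{GNY} roughly double this saving, and Blomer and Lutsko~\cite{BL} obtain
\[
\delta_n=1+1/\sqrt2+O(1/n).
\]
After an integration over $z=w$, they reach $2+O(1/n)$.

Chatzakos, Dimakis and Katsivelos~\cite{CDK} have recently proved~\eqref{eq:saving} with $\delta_n=\min\{n/2,2\}$ for each $w$ and almost all $z$. They also show that $\delta_n>2$ is impossible when $z$ and $w$ are the identity matrix. As they point out, their argument leaves three problems open:
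\begin{itemize}
\item to exhibit an explicit centre $z$ at which the improved bound holds;
\item to find one set of centres $z$, of full measure, which serves for all $w$;
\item to treat the diagonal $z=w$.
\end{itemize}
The same problems arise in rank one in the work of Chatzakos and Dimakis~\cite{CD}, who single out the last as the hardest.

Here we solve all three for large $n$, with a saving of at least $n-1$ in place of $2$, and we determine the exact exponent at almost every point of the diagonal. For Euclidean ellipsoids, the gain from irrationality is a classical theme; see Jarn\'ik~\cite{Jar} and Bentkus and G\"otze~\cite{BG}.

\subsection{Main results}
We first describe the explicit centres. For $j\ge2$, let
\[
\vartheta_j=\bigl(1,2^{1/j},\ldots,2^{(j-1)/j}\bigr)^\top\in\R^j .
\]
Put $m=10^{12}$ and, for large $n$, put $l=n-2m$. Let $\Psi$ be the $l\times m$ matrix formed by placing $m$ copies of the column $\vartheta_{m+1}$ in block diagonal position and appending zero rows. Define
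\begin{equation}\label{eq:z0}
C=\bigl(\vartheta_l\vartheta_m^\top\ \big|\ \Psi\bigr),
\qquad
z_0=\begin{pmatrix}I_l&-C\\0&I_{2m}\end{pmatrix}\in G.
\end{equation}
We also set
\[
\Theta=\sup\{\Re\rho:~\zeta(\rho)=0\}\in[1/2,1].
\]

\begin{theorem}\label{thm:upper}
There is an absolute constant $n_0$ such that, for each $n\ge n_0$, there is a set $\cD_n\subseteq G$ of full Haar measure, containing $gz_0$ for all $g\in\SL_n(\Q)$, with the following property. For every $z\in\cD_n$, every $w\in G$ and every $\eps>0$,
\[
E(T;z,w)\ll T^{n(n-2)+\Theta+\eps},\qquad T\ge1.
\]
\end{theorem}

The set $\cD_n$ is defined by a Diophantine condition in Section~\ref{sec:def}. Theorem~\ref{thm:upper} is unconditional, and it gives~\eqref{eq:saving} with $\delta_n=n-\Theta\ge n-1$. Our second result shows that this saving cannot be increased.

\begin{theorem}\label{thm:lower}
Let $n\ge n_0$. For almost all $z\in G$,
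\[
\limsup_{T\to\infty}\frac{\log|E(T;z,z)|}{\log T}=n(n-2)+\Theta .
\]
Moreover, for each $\theta<\Theta$, the bound $E(T;z,z)\ll T^{n(n-2)+\theta}$ fails for all $z$ in an open dense subset of $G$.
\end{theorem}

The set $\SL_n(\Q)z_0$ is dense in $G$. Hence, for any fixed $n\ge n_0$, the Riemann Hypothesis is equivalent to the validity of
\[
E(T;z,z)\ll T^{n(n-2)+1/2+\eps}
\]
for all $z\in\SL_n(\Q)z_0$ and all $\eps>0$.

\subsection{General notation and conventions}
Throughout, $n$ is fixed and exceeds a sufficiently large absolute constant, and
\[
m=10^{12},\qquad k=\lfloor n/10^5\rfloor .
\]
Note that $d-n=n(n-2)$. The constants implied by $O$, $\ll$, $\gg$ and $\asymp$ may depend on $n$, $z$, $w$, $\eps$ and the fixed smooth functions that we introduce. In Section~\ref{sec:background} they depend only on the dimensions of the matrices involved.

We write $|x|$ for the Euclidean norm of a vector. For a real vector or matrix $M$, we denote by $|M|_\infty$ the largest absolute value of an entry, and by $\dZ{M}$ the largest distance from an entry to $\Z$. The singular values of $M$ are $\sigma_1(M)\ge\sigma_2(M)\ge\cdots$.

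We put $\e(x)=\exp(2\pi ix)$ and $\widehat f(\xi)=\int_\R f(x)\e(-\xi x)\,dx$. The symbol $\Gamma(\cdot)$ denotes Euler's function, and $\int_{(c)}$ is an integral over the vertical line with real part $c$.

Given $z,w\in G$, we set $P=(zz^\top)^{-1}$ and $R=ww^\top$, so that
\[
F(\gamma)=\|z^{-1}\gamma w\|^2=\tr(\gamma^\top P\gamma R).
\]

\subsection{Outline of the approach}
We compare the sharp cut-off in $F(\gamma)/T^2$ with one that is smoothed at the scale $T^{-1/2}$.

The smoothed count is evaluated in Section~\ref{sec:low}, for all $z$ and $w$, in the spectral framework of Blomer and Lutsko~\cite{BL}. The largest error comes from the most degenerate Eisenstein series. Estimating its contribution by absolute values, as in~\cite{BL}, saves $T^{n/2}$. We move the contour instead, and this is where the zeros of $\zeta$ appear.

The difference between the two counts is controlled by sums of $\e(\alpha F(\gamma))$, which we treat in Section~\ref{sec:high}. We write $\gamma=AB$ and remove the conditions $\det A=\det B=1$ by the Cauchy--Schwarz inequality. This use of the group law comes from the work of Bourgain and Kontorovich~\cite{BK}. Since we need a very precise count of the whole ball, we choose the factorisation by Minkowski reduction. The conditions linking $A$ and $B$ then become linear inequalities, which can be separated exactly at a logarithmic cost.

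Differencing in the manner of Birch~\cite{Birch} and Davenport~\cite{Dav} then leads to a counting problem in which $w$ enters only through an auxiliary real matrix $V$. Our Diophantine condition is uniform in $V$, which is why it serves for every $w$.

\section{Background on matrices and lattices}\label{sec:background}

\subsection{Singular values}

\begin{lemma}\label{lem:select}
If $\sigma_j(M)\ge\sigma>0$, then some $j$ columns of $M$ form a matrix $M'$ with $\sigma_j(M')\gg\sigma$. Moreover, $M$ has a $j\times j$ submatrix $M''$ with $\sigma_j(M'')\gg\sigma$.
\end{lemma}

\begin{proof}
There is a matrix $O$ with $j$ orthonormal rows such that $|Mx|\ge\sigma|Ox|$ for all $x$. By the Cauchy--Binet formula, some $j\times j$ minor of $O$ is $\gg1$ in absolute value. Thus $|Ox|\gg|x|$ for $x$ supported on the corresponding coordinates. This proves the first assertion. Applying it to the transpose of $M'$ gives the second.
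\end{proof}

\begin{lemma}\label{lem:random}
Let $M$ be a real matrix with $n$ columns and $\sigma=\sigma_{4j}(M)>0$. Let $r\ge4j$ and $H\ge1$, and choose $Y\in\Z^{n\times r}$ uniformly at random subject to $|Y|_\infty\le H$. Then, outside an event of probability $O(H^{-4j^2})$,
\[
\sigma_j(MY)\gg\frac{\sigma^2}{H\sigma_1(M)}.
\]
\end{lemma}

\begin{proof}
Reveal the columns $y$ of $Y$ one at a time. Let $\Pi$ be the projection onto the orthogonal complement of the vectors $My'$, where $y'$ runs over the columns already accepted. We accept $y$ if $|\Pi My|\ge c\sigma$, where $c>0$ is a small constant, and we stop when $2j$ columns have been accepted.

At each step $M-\Pi M$ has rank less than $2j$, so $\sigma_{2j}(\Pi M)\ge\sigma$. By Lemma~\ref{lem:select}, there are $2j$ coordinates such that $|\Pi Mx|\ge2c\sigma|x|$ for all $x$ supported on them. Once the other coordinates are fixed, at most one $y$ is rejected. Hence each rejection has conditional probability $O(H^{-2j})$, and $2j$ rejections occur with probability $O(H^{-4j^2})$.

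Otherwise $2j$ columns are accepted, and then
\[
(c\sigma)^{2j}\le\sigma_1(MY)\cdots\sigma_{2j}(MY)\le\sigma_1(MY)^j\sigma_j(MY)^j .
\]
Since $\sigma_1(MY)\ll H\sigma_1(M)$, the result follows.
\end{proof}

\subsection{Small fractional parts of linear forms}
For a linear map $\cL:\R^q\to\R^p$ and $U\ge1$, define
\[
\omega_\cL(U,\delta)=U^{-q}\,\#\{x\in\Z^q:~|x|_\infty\le U,\ \dZ{\cL x}\le\delta\}.
\]
Splitting the range of $x$ into cubes of side $U$ and taking differences within each cube, we see that, uniformly in $c\in\R^p$,
\begin{equation}\label{eq:inhom}
\#\{x\in\Z^q:~|x|_\infty\le U,\ \dZ{\cL x+c}\le\delta\}\ll U^q\omega_\cL(U,2\delta).
\end{equation}

We need a variant of Davenport's shrinking lemma~\cite[Chapter~12]{Dav} that does not require $\cL$ to be symmetric.

\begin{lemma}\label{lem:shrink}
If $0<\delta<1/2$ and $1\le Z\le\min\{U,\delta^{-8}\}$, then
\[
\omega_\cL(U,\delta)^9\ll\omega_\cL(U/Z,\delta/Z).
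\]
\end{lemma}

\begin{proof}
Put $\omega=\omega_\cL(U,\delta)$, so that $\omega\ll1$. The lattice
\[
\{(x/U,(\cL x-y)/\delta):~x\in\Z^q,\ y\in\Z^p\}
\]
has covolume $U^{-q}\delta^{-p}$. Its successive minima $\lambda_i$ for the norm $|\cdot|_\infty$ are at most $1/\delta$, and the number of its points of norm at most $\tau$ is $\asymp\prod_i\max\{1,\tau/\lambda_i\}$. Let $h$ be the number of $i$ with $\lambda_i\le1$. Comparing $\tau=1$ with $\tau=1/Z$, we get
\[
\omega_\cL(U/Z,\delta/Z)\gg Z^{q-h}\omega .
\]
This suffices if $h\le q$. If $h>q$, then Minkowski's second theorem gives
\[
\omega\delta^{-p}\asymp\prod_{\lambda_i>1}\lambda_i\le\delta^{h-p-q},
\]
and therefore $Z^{q-h}\ge\delta^{8(h-q)}\gg\omega^8$.
\end{proof}

\section{Diophantine centres}

\subsection{The Diophantine condition}\label{sec:def}
For a real $n\times n$ matrix $P$ and a real $j\times j$ matrix $V$, let $\omega_{P,V}$ denote $\omega_\cL$ for the map $\cL X=PXV$ on $n\times j$ matrices. If $V'$ is a square submatrix of $V$, then
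\begin{equation}\label{eq:submatrix}
\omega_{P,V}(H,\delta)\ll\omega_{P,V'}(H,2\delta).
\end{equation}
To see this, fix the columns of $X$ that correspond to deleted rows of $V$, ignore the conditions that correspond to deleted columns, and apply~\eqref{eq:inhom}.

We call a real $k\times k$ matrix $V$ \emph{$H$-admissible} if
\[
\sigma_k(V)\ge H^{-180}\qquad\text{and}\qquad
\sigma_1(V)\le\min\{H^{100n},H^7\sigma_k(V)\}.
\]
We call $P$ \emph{Diophantine} if
\begin{equation}\label{eq:dioph}
\omega_{P,V}(H,H^{-194})\ll H^{-mk}
\end{equation}
for all $H\ge2$ and all $H$-admissible $V$, with a constant depending only on $P$. Finally, we set
\[
\cD_n=\{z\in G:~(zz^\top)^{-1}\text{ is Diophantine}\}.
\]
It is enough to check~\eqref{eq:dioph} for large $H$.

\subsection{Explicit centres}
The following estimates are classical; see Perron~\cite{Per}.

\begin{lemma}\label{lem:perron}
Fix $j\ge2$. For $x\in\Z^j\setminus\{0\}$ and $\xi\in\R\setminus\{0\}$,
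\[
|\vartheta_j^\top x|\gg|x|^{1-j}\qquad\text{and}\qquad
\dZ{\xi\vartheta_j}\gg\min\{|\xi|,|\xi|^{-1/(j-1)}\}.
\]
\end{lemma}

\begin{proof}
The entries of $\vartheta_j$ form a basis of $\Q(2^{1/j})$. The first bound follows by taking the norm of the nonzero algebraic integer $\vartheta_j^\top x$.

For the second, let $y\in\Z^j$ satisfy $|\xi\vartheta_j-y|_\infty=\dZ{\xi\vartheta_j}=\delta$. If $y=0$, then $\delta\ge|\xi|$. Otherwise $|\xi|\gg1$. Let $\beta\neq0$ be the element with coordinates $y$ in the dual basis for the trace form. Then $\beta=\xi+O(\delta)$, and its other conjugates are $O(\delta)$. Its norm is $\gg1$ in absolute value, so $|\xi|\delta^{j-1}\gg1$.
\end{proof}

\begin{lemma}\label{lem:explicit}
For every $g\in\SL_n(\Q)$, we have $gz_0\in\cD_n$.
\end{lemma}

\begin{proof}
Let $z=gz_0$ and $P=(zz^\top)^{-1}$, and choose an integer $q\ge1$ such that $qg$ is integral. By~\eqref{eq:z0}, the upper right block of $(qg)^\top P(qg)$ is $q^2C$. Hence there are integer matrices $U_0,U_1,U_2$, the last two of size $n\times m$, with
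\[
U_0^\top PU_1=q^2\Psi\qquad\text{and}\qquad U_0^\top PU_2=q^2\vartheta_l\vartheta_m^\top .
\]
Let $H$ be large and let $V$ be $H$-admissible. Put $U=U_1$ if $\sigma_k(V)\le H^m$, and $U=U_2$ otherwise. We claim that
\begin{equation}\label{eq:claim}
\dZ{PUYV}\gg H^{-180},\qquad Y\in\Z^{m\times k},\quad 0<|Y|_\infty\le2H.
\end{equation}

In the first case, $q^2YV$ has an entry $\xi$ with $H^{-180}\ll|\xi|\ll H^{m+8}$. The entries of $\xi\vartheta_{m+1}$ occur in $U_0^\top PUYV$, and Lemma~\ref{lem:perron} gives $\dZ{\xi\vartheta_{m+1}}\gg H^{-180}$.

In the second case, $|\vartheta_m^\top Y|\gg H^{1-m}$ by Lemma~\ref{lem:perron}. Thus $q^2\vartheta_m^\top YV$ has an entry $\xi$ with $1\ll|\xi|\ll H^{100n+1}$. The vector $\xi\vartheta_l$ is a column of $U_0^\top PUYV$, and
\[
\dZ{\xi\vartheta_l}\gg H^{-(100n+1)/(l-1)}\ge H^{-180}.
\]
As $U_0$ is a fixed integer matrix, \eqref{eq:claim} follows in both cases.

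Now let $X$ run over the matrices counted by $\omega_{P,V}(H,H^{-194})$, and let $Y\in\Z^{m\times k}$ satisfy $|Y|_\infty\le H$. By~\eqref{eq:claim}, distinct pairs $(X,Y)$ give distinct matrices $X+UY$. These have entries $O(H)$, so there are $O(H^{nk-mk})$ matrices $X$, which is~\eqref{eq:dioph}.
\end{proof}

\subsection{Typical centres}

\begin{lemma}\label{lem:typical}
The set $\cD_n$ has full Haar measure in $G$.
\end{lemma}

\begin{proof}
Let $P$ range over a fixed cube in the space of symmetric matrices. For large $H$, call $P$ \emph{$H$-bad} if
\[
\omega_{P,V}(H,H^{-193})>H^{-mk}
\]
for some $k\times k$ matrix $V$ with all singular values in $[H^{-181},H^{101n}]$. We show that the $H$-bad matrices lie in a set of measure $O(1/H)$.

This proves the lemma. Indeed, by the Borel--Cantelli lemma, almost every $P$ is then $H$-bad for only finitely many powers of two $H$. Rounding $H$ up to a power of two, and using $\omega_{cP,V}=\omega_{P,cV}$, we see that $cP$ is Diophantine for such $P$ and all $c>0$. Hence almost every positive definite matrix of determinant one is Diophantine.

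Let $P$ be $H$-bad. Use Lemma~\ref{lem:select} to choose a $2m\times2m$ submatrix of $V$, apply~\eqref{eq:submatrix}, and round the entries of the submatrix to multiples of $H^{-195}$. We obtain a matrix $V'$, from a set of $O(H^{500m^2n})$ possibilities, such that $\sigma_{2m}(V')\gg H^{-181}$ and the system
\begin{equation}\label{eq:system}
X\in\Z^{n\times2m},\qquad |X|_\infty\le H,\qquad \dZ{PXV'}\le3H^{-193}
\end{equation}
has $\gg H^{2mn-mk}$ solutions.

Put $q=500m$, and consider any subspace of $\R^n$ of dimension at most $2qm$. If the columns of $X$ have rank less than $m$ modulo this subspace, then some $m$ of them lie in the span of the subspace and the other $m$ columns. The number of such $X$ is
\[
O\bigl(H^{mn+m(2qm+m)}\bigr)=o\bigl(H^{2mn-mk}\bigr).
\]
We can therefore choose solutions $X_1,\ldots,X_q$ of~\eqref{eq:system}, one after another, so that $\mathbf X=(X_1|\cdots|X_q)$ has rank at least $qm$. With $\mathbf V=\diag(V',\ldots,V')$, we have
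\begin{equation}\label{eq:big}
\dZ{P\mathbf X\mathbf V}\le3H^{-193}.
\end{equation}

We now fix $\mathbf X$ and $V'$ and bound the measure of the set of $P$ satisfying~\eqref{eq:big}. Put $h=qm/2$, and let $S$ index $2h$ independent rows of $\mathbf X$, which form a matrix $\mathbf X_S$. The singular values of $\mathbf X_S$ are $O(H)$ and their product is at least $1$. Hence $\sigma_h(\mathbf X_S)\gg H^{-1}$. By Lemma~\ref{lem:select}, the matrix $\mathbf X_S\mathbf V$ has an $h\times h$ submatrix $M$ with $\sigma_h(M)\gg H^{-182}$.

The image $\cK$ of a fixed cube in $\R^h$ under a map $p\mapsto pM+c$ is convex and contains a ball of radius $\gg H^{-182}$. So there are $O(H^{182h}\vol\cK)$ integer points within distance $1$ of $\cK$. It follows that the set of $p$ in the cube with $\dZ{pM+c}\le3H^{-193}$ has measure $O(H^{-11h})$, uniformly in $c$.

The entries $P_{ij}$ with $i\notin S$ and $j\in S$ are independent coordinates. We fix the remaining coordinates and apply the last bound to each row $i\notin S$. Thus~\eqref{eq:big} holds on a set of measure
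\[
O\bigl(H^{-11h(n-2h)}\bigr)=O\bigl(H^{-4qmn}\bigr).
\]
There are $O(H^{2qmn})$ choices of $\mathbf X$ and $O(H^{qmn})$ choices of $V'$, so the total measure is $O(H^{-qmn})$.
\end{proof}

\section{Estimating the high-frequency contribution}\label{sec:high}

\subsection{Preliminary discussion}
In this section $z\in\cD_n$, $w\in G$ and $T$ is large. Fix a smooth compactly supported function $W:\R\to[0,1]$ with $W=1$ on $[0,2]$, and put
\[
S(\alpha)=\sum_{\gamma\in\Gamma}W\bigl(F(\gamma)/T^2\bigr)\e(\alpha F(\gamma)).
\]
The trivial bound is $S(\alpha)\ll T^d$. We first estimate bilinear sums over arbitrary integer matrices, and then reduce $S(\alpha)$ to such sums.

Let $\mathbf t=(t_1,\ldots,t_n)$ satisfy $1\le t_i\ll T$. We denote by $\cA_{\mathbf t}$ the set of $A\in\Z^{n\times n}$ whose columns satisfy $|a_i|\le2t_i$. We denote by $\cB_{\mathbf t}$ the set of $B\in\Z^{n\times n}$ whose rows satisfy $|b_i|\le C_0T/t_i$, where $C_0$ is a large constant depending on $n$, $z$ and $w$. Thus
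\[
\#\cA_{\mathbf t}\,\#\cB_{\mathbf t}\ll T^{n^2}.
\]

\subsection{Bilinear sums}

\begin{lemma}\label{lem:bilinear}
Assume that at least $n/7$ of the $t_i$ lie in $[T^{1/8},T^{7/8}]$, and that $T^{1/4}/2\le|\alpha|T^2\le2T^{n+1}$. Then, for any complex weights with $|u(A)|,|v(B)|\le1$,
\[
\sum_{A\in\cA_{\mathbf t}}\sum_{B\in\cB_{\mathbf t}}u(A)v(B)\e(\alpha F(AB))\ll T^{n^2-2n}.
\]
\end{lemma}

\begin{proof}
Put $H=T^{1/100}$ and $r=16k$. The interval $[T^{1/8},T^{7/8}]$ is a union of $75$ intervals of the form $[a,aH]$. One of them contains $t_i$ for at least $n/525\ge2r$ indices $i$. Choose disjoint sets $I_1,I_2$ of $r$ such indices each, and put $b=T/(aH)$. Then $a,b\ge T^{1/8}$, and
\[
t_i\ge a,\qquad T/t_i\ge b\qquad(i\in I_1\cup I_2).
\]
Let $A_\nu$ consist of the columns of $A$, and $B_\nu$ of the rows of $B$, indexed by $I_\nu$.

Fix all the other columns and rows, and extend $u$ and $v$ by zero. Cover the ranges of $A_1,A_2$ by disjoint cubes with $\lceil a\rceil$ integers on each side, and those of $B_1,B_2$ by disjoint cubes with $\lceil b\rceil$ integers on each side. The total number of terms is still $O(T^{n^2})$. So it suffices to show that the mean value $\Sigma$ of the summand over a product of four such cubes is $O(T^{-2n})$.

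The matrix $AB$ equals $A_1B_1+A_2B_2$ plus a fixed matrix. Hence the summand is the product of
\[
\e\bigl(2\alpha\tr(A_1^\top PA_2B_2RB_1^\top)\bigr)
\]
and of factors of modulus at most $1$, each independent of at least one of $A_1,A_2,B_1,B_2$. We apply the Cauchy--Schwarz inequality three times, duplicating $A_2$, $B_2$ and $B_1$, and denote the respective differences by $X$, $Y$ and $Y'$. Summing the resulting geometric progressions in $A_1$, we obtain
\[
|\Sigma|^8\ll(ab^2)^{-nr}\sum_{\substack{|X|_\infty\le a\\ |Y|_\infty,|Y'|_\infty\le b}}\
\prod_{i,j}\min\left\{1,\frac1{a\dZ{(PXV)_{ij}}}\right\},
\]
where $X\in\Z^{n\times r}$, $Y,Y'\in\Z^{r\times n}$ and
\[
V=2\alpha\,YR(Y')^\top .
\]

Let $\Omega(U_1,U_2,U_3;\delta)$ be $(U_1U_2U_3)^{-nr}$ times the number of triples $X,Y,Y'$ with entries bounded by $U_1,U_2,U_3$, respectively, and with $\dZ{PXV}\le\delta$. Sorting the matrices $PXV$ modulo $1$ into cubes of side $1/\lceil a\rceil$ and using~\eqref{eq:inhom}, we get
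\[
|\Sigma|^8\ll(\log T)^{nr}\,\Omega(a,b,b;1/a).
\]
The matrix $PXV$ is linear in each of $X$, $Y$ and $Y'$. We apply Lemma~\ref{lem:shrink} to these variables in turn, with $Z=a/H$, $b/H$ and $b/H$, each time using H\"older's inequality in the other two variables. This is permitted since $Z\le T$ and $\delta\le T^{-1/8}$ at every step. As $H^3/(ab)^2=H^{-195}$ and $8\cdot9^3=5832$, we arrive at
\begin{equation}\label{eq:weyl}
|\Sigma|^{5832}\ll T^{\eps}\,\Omega(H,H,H;H^{-195}).
\end{equation}

Now choose $Y$ and $Y'$ at random with entries bounded by $H$. Apply Lemma~\ref{lem:random} first with $M=R$ and $j=4k$, and then with $M=YR$ and $j=k$. Outside an event of probability $O(H^{-4k^2})$, we find that
\[
\sigma_{4k}(YR)\gg H^{-1}\qquad\text{and}\qquad\sigma_k(V)\gg|\alpha|H^{-4}.
\]
By Lemma~\ref{lem:select}, the matrix $V$ then has a $k\times k$ submatrix $V'$ with
\[
|\alpha|H^{-4}\ll\sigma_k(V')\le\sigma_1(V')\ll|\alpha|H^2 .
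\]
Since $H^{-175}\ll|\alpha|\ll H^{100n-100}$, this submatrix is $H$-admissible. By~\eqref{eq:submatrix} and~\eqref{eq:dioph},
\[
\Omega(H,H,H;H^{-195})\ll H^{-4k^2}+H^{-mk}\ll T^{-12000n},
\]
where we have used $4k\ge m$ and $mk/100\ge12000n$. Together with~\eqref{eq:weyl}, this gives $\Sigma\ll T^{-2n}$.
\end{proof}

\subsection{Factorisation of matrices}\label{sec:factor}
Let $\cM$ be the set of Minkowski reduced positive definite $n\times n$ matrices, with no normalisation of signs. We use the following classical facts; see~\cite[Chapter~12]{Cas}.
\begin{itemize}
\item Among positive definite matrices, $\cM$ is defined by finitely many linear inequalities with integer coefficients.
\item Every orbit $\{U^\top QU:~U\in\Gamma\}$ of a positive definite matrix meets $\cM$, and $\cM\cap U^\top\cM U\neq\emptyset$ for only finitely many $U\in\Gamma$.
\item If $Q\in\cM$, then $2|Q_{ij}|\le Q_{ii}$ for $i\ne j$, and $Q_{11}\cdots Q_{nn}\asymp\det Q$.
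\end{itemize}
For positive definite $Q$, put
\[
\chi(Q)=\frac{\mathbf 1_\cM(Q)}{\#\{U\in\Gamma:~U^\top QU\in\cM\}}.
\]
Then $\sum_{U\in\Gamma}\chi(U^\top QU)=1$. Furthermore, $\chi(Q)$ is determined by which members of a fixed finite list of integral linear inequalities $Q$ satisfies.

Set $J=\lceil T^{n/2}\rceil$ and $Q_\gamma=J\gamma^\top\gamma+I_n$. We insert $\sum_U\chi(U^\top Q_\gamma U)=1$ into $S(\alpha)$ and write $A=\gamma U$ and $B=U^{-1}$. This gives the identity
\begin{equation}\label{eq:identity}
S(\alpha)=\sum_{A,B\in\Gamma}\chi(Q)\,W\bigl(F(AB)/T^2\bigr)\e(\alpha F(AB)),
\end{equation}
where
\begin{equation}\label{eq:Q}
Q=JA^\top A+(BB^\top)^{-1}.
\end{equation}
Since $Q_{ii}\ge J$, there are unique powers of two $t_i\ge1$ with
\begin{equation}\label{eq:type}
Jt_i^2\le Q_{ii}<4Jt_i^2 .
\end{equation}
We call $\mathbf t=(t_1,\ldots,t_n)$ the \emph{type} of $(A,B)$.

\begin{lemma}\label{lem:type}
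Suppose that a pair $(A,B)$ of type $\mathbf t$ gives a nonzero term in~\eqref{eq:identity}. Then $t_i\ll T$, $A\in\cA_{\mathbf t}$, $B\in\cB_{\mathbf t}$, and
\[
T^{-n/4}\sigma_n(AB)^{-1}\ll t_1\cdots t_n\ll T^{3n/4}.
\]
\end{lemma}

\begin{proof}
Put $\gamma=AB$, so that $\|\gamma\|\ll T$. From $J|a_i|^2\le Q_{ii}$ we get $A\in\cA_{\mathbf t}$. Since $Q^{-1}=BQ_\gamma^{-1}B^\top$ and $Q\in\cM$, Hadamard's inequality yields
\[
\frac{|b_i|^2}{JT^2}\ll(Q^{-1})_{ii}\le\frac{1}{\det Q}\prod_{j\ne i}Q_{jj}\ll\frac1{Jt_i^2}.
\]
Thus $B\in\cB_{\mathbf t}$, and $t_i\ll T$ because $|b_i|\ge1$. Finally,
\[
t_1\cdots t_n\asymp(J^{-n}\det Q_\gamma)^{1/2}=\prod_{j=1}^n\bigl(\sigma_j(\gamma)^2+J^{-1}\bigr)^{1/2}.
\]
The singular values of $\gamma$ have product $1$, so the right-hand side is at least $J^{-1/2}/\sigma_n(\gamma)$. It is $O(T^{n-1}J^{-1/2})$ if $\sigma_n(\gamma)\le J^{-1/2}$, and $O(1)$ otherwise.
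\end{proof}

\subsection{Bounding the exponential sum}

\begin{lemma}\label{lem:S}
Uniformly for $T^{1/4}\le|\alpha|T^2\le T^{n+1}$,
\[
S(\alpha)\ll T^{n(n-2)+\eps}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:type}, only $O((\log T)^n)$ types occur in~\eqref{eq:identity}, so we may fix $\mathbf t$. Call an index $i$ \emph{small} if $t_i<T^{1/8}$ and \emph{large} if $t_i>T^{7/8}$. Let $p$ and $q$ be the numbers of small and large indices.

\smallskip
\emph{Case 1: $t_1\cdots t_n\le T^{n/4-1}$.}
By Lemma~\ref{lem:type}, the singular values of $\gamma=AB$ satisfy $\sigma_1\ll T$ and $\sigma_n^{-1}\ll T^{n/2-1}$. The weights $\chi(Q)$ attached to a given $\gamma$ are nonnegative and sum to $1$, so it suffices to count such $\gamma$.

The translates by elements of $\Gamma$ of a small neighbourhood of the identity are disjoint. Hence the count is bounded by a constant times the Haar measure of a region of the same form. In the coordinates $\log\sigma_i$, each of which ranges over an interval of length $O(\log T)$, the Haar density is
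\[
\ll\prod_{i<j}\frac{\sigma_i}{\sigma_j}
=\sigma_n^{-2}\prod_{i=1}^{n-1}\sigma_i^{2(n-1-i)}
\ll T^{n-2+(n-1)(n-2)}=T^{n(n-2)}.
\]

\smallskip
\emph{Case 2: $pq\ge4n$.}
Fix $B$ and the columns of $A$ whose indices are not large. If $i$ is small and $j$ is large, then $|Q_{ij}|\le2Jt_i^2$. By~\eqref{eq:Q}, this leaves $O(t_i^2)=O(T^{1/4})$ values for the integer $a_i^\top a_j$. The $p$ columns with small indices are linearly independent. Once their products with $a_j$ are given, there are therefore $O(t_j^{n-p})$ choices of $a_j$. So each large column has $O(t_j^nT^{-5p/8})$ choices, and the number of pairs $(A,B)$ is
\[
O\bigl(T^{n^2-5pq/8}\bigr)=O\bigl(T^{n(n-2)}\bigr).
\]

\smallskip
\emph{Case 3: $t_1\cdots t_n>T^{n/4-1}$ and $pq<4n$.}
Put $\nu=n-p-q$. The bounds $T^{n/4-1}<t_1\cdots t_n\ll T^{3n/4}$ and $1\le t_i\ll T$ give
\[
\frac n4-1\le\frac n8+\frac{3\nu}4+\frac{7q}8+o(1),
\qquad
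\frac{7n}8-\frac{3\nu}4-\frac{7p}8\le\frac{3n}4+o(1).
\]
Since $\min\{p,q\}<2\sqrt n$, one of these implies $\nu\ge n/6-3\sqrt n\ge n/7$. Thus $\mathbf t$ is as in Lemma~\ref{lem:bilinear}.

We restrict the sum to $A\in\cA_{\mathbf t}\cap\Gamma$ and $B\in\cB_{\mathbf t}\cap\Gamma$, and separate the variables. Consider the product of $\chi(Q)$ and the indicator function of~\eqref{eq:type}. By~\eqref{eq:Q}, it is a fixed polynomial in $O(1)$ indicator functions of conditions
\[
x(A)+y(B)\ge0,
\]
where $x(A)$ and $y(B)$ are integers of size $T^{O(1)}$. Choose an integer $N_0=T^{O(1)}$ exceeding $2|x(A)+y(B)|$ for all $A,B$. Fourier expansion modulo $N_0$ writes each indicator function exactly as
\[
\sum_{h\bmod N_0}c_h\,\e\bigl(hx(A)/N_0\bigr)\e\bigl(hy(B)/N_0\bigr),
\qquad \sum_{h\bmod N_0}|c_h|\ll\log T.
\]
Next, write $W(x)=\int\widehat W(\xi)\e(\xi x)\,d\xi$. The range $|\xi|>T^{1/4}/2$ contributes $O(1)$, and the rest replaces $\alpha$ by $\alpha+\xi/T^2$. We absorb the conditions $\det A=\det B=1$ into the weights and apply Lemma~\ref{lem:bilinear}, which completes the proof.
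\end{proof}

\section{Evaluation of the low-frequency contribution}\label{sec:low}

In this section $z,w\in G$ are arbitrary.

\subsection{Background on the spectral expansion}
Let $f$ be a function on $G$ that is invariant under $\mathrm{SO}(n)$ on both sides. For $\mu\in\C^n$ with $\sum\mu_i=0$, its spherical transform is
\[
\widetilde f(\mu)=\int f(b)\prod_{i=1}^nb_{ii}^{-\mu_i}\,da\prod_{i<j}db_{ij}.
\]
Here $b$ runs over the upper triangular matrices in $G$ with positive diagonal $a$, and $da$ is a Haar measure on the group of such diagonals. For smooth compactly supported $f$, the pre-trace formula reads
\begin{equation}\label{eq:pretrace}
\sum_{\gamma\in\Gamma}f(z^{-1}\gamma w)=\int\widetilde f(\mu_\varpi)\varpi(z)\overline{\varpi(w)}\,d\varpi,
\end{equation}
where the integral is over the discrete and continuous spectrum of $\Gamma\backslash G/\mathrm{SO}(n)$; see~\cite[Section~2.2]{BL}. We need two facts about this spectrum.

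First, by~\cite[Lemma~1]{BL}, for $y\in\R^n$ with $\sum y_i=0$,
\begin{equation}\label{eq:localweyl}
\int_{|\Im\mu_\varpi-y|\le1}|\varpi(z)|^2\,d\varpi\ll\prod_{i<j}(1+|y_i-y_j|).
\end{equation}

Second, we use the classification of M{\oe}glin and Waldspurger~\cite{MW} and the Jacquet--Shalika bound, in the form given in~\cite[Section~2.5]{BL}. Each $\varpi$ comes with a decomposition $n=\sum_hf_h\ell_h$. The entries of $\mu_\varpi$ split into strings
\[
\nu+\frac{\ell_h-1}2,\ \nu+\frac{\ell_h-3}2,\ \ldots,\ \nu-\frac{\ell_h-1}2,
\]
with $f_h$ strings for each $h$. Here $\Re\nu=0$ if $f_h=1$, and $|\Re\nu|\le1/2$ if $f_h\ge2$.

Let $\mathcal S_j$, for $0\le j\le n-1$, be the part of the spectrum on which
\[
\max_h\,(\ell_h+\mathbf 1_{f_h\ge2})=n-j.
\]
For $\varpi\in\mathcal S_j$ we have
\begin{equation}\label{eq:realpart}
|\Re\mu_\varpi|_\infty\le(n-j-1)/2,
\end{equation}
and all but at most $j+1$ entries of $\mu_\varpi$ have the same imaginary part. Thus, for $Y\ge1$, the vectors $\Im\mu_\varpi$ of length at most $Y$ are covered by $O(Y^{j+1})$ unit balls, for each of which the product in~\eqref{eq:localweyl} is $O(Y^{(j+1)(n-1)})$. By the Cauchy--Schwarz inequality,
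\begin{equation}\label{eq:mass}
\int_{\varpi\in\mathcal S_j,\ |\Im\mu_\varpi|\le Y}|\varpi(z)\varpi(w)|\,d\varpi\ll Y^{n(j+1)}.
\end{equation}

The part $\mathcal S_0$ consists of the constant function. The part $\mathcal S_1$ consists of the Eisenstein series attached to the partition $(n-1,1)$ and the constant function, namely
\[
\cE(z,u)=\frac{Z(z,u)}{\zeta(u)},\qquad\text{where}\quad
Z(z,u)=\sum_{x\in\Z^n\setminus\{0\}}|x^\top z|^{-u},
\]
continued to the line $\Re u=n/2$. The Epstein zeta function $Z(z,u)$ is holomorphic for $u\ne n$, is real analytic in $z$, and satisfies
\begin{equation}\label{eq:fe}
\pi^{-u/2}\Gamma\left(\frac u2\right)Z(z,u)=\pi^{-(n-u)/2}\Gamma\left(\frac{n-u}2\right)Z\bigl((z^\top)^{-1},n-u\bigr);
\end{equation}
see~\cite{Ter}. By convexity,
\begin{equation}\label{eq:convex}
Z(z,u)\ll(1+|u|)^n,\qquad 0\le\Re u\le n,\quad |u-n|\ge1.
\end{equation}
The left Haar measure on the matrices $b$ is $\prod_ib_{ii}^{i-n}\,da\prod_{i<j}db_{ij}$, and the last row of $b$ has length $b_{nn}$. Hence the parameter $\mu(u)$ of $\cE(\cdot,u)$ is given by
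\[
\mu_i(u)=\frac{n+1}2-i-\frac un+u\,\mathbf 1_{i=n},
\]
and the constant function has parameter $\mu(0)$. The contribution of $\mathcal S_1$ to~\eqref{eq:pretrace} is a nonzero constant multiple of
\[
\int_{(n/2)}\widetilde f(\mu(u))\,\cE(z,u)\cE(w,n-u)\,du .
\]

\subsection{The transform of a power of the norm}
Let $h_s(\mu)$ be the spherical transform of $\|g\|^{-s}$. The following computation is equivalent to the one in the proof of~\cite[Lemma~3]{BL}. We write
\[
\Gamma(s/2)\|b\|^{-s}=\int_0^\infty e^{-y\|b\|^2}y^{s/2-1}\,dy,
\]
integrate over the $d/2$ entries above the diagonal, and take the numbers $yb_{ii}^2$ as new variables. With a constant $\kappa>0$, this gives
\begin{equation}\label{eq:h}
h_s(\mu)=\frac{\kappa}{\Gamma(s/2)}\prod_{i=1}^n\Gamma(\beta_i),
\qquad \beta_i=\frac{s-d/2-n\mu_i}{2n}.
\end{equation}
The integral converges absolutely if all $\Re\beta_i>0$, and we use~\eqref{eq:h} to continue it. In particular,
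\begin{equation}\label{eq:hu}
h_s(\mu(u))=\frac{\kappa}{\Gamma(s/2)}\,\Gamma\left(\frac{s-(n-1)u}{2n}\right)\prod_{i=1}^{n-1}\Gamma\left(\frac{s+u-ni}{2n}\right).
\end{equation}

\begin{lemma}\label{lem:stirling}
Let $\Re s$ and $\Re\mu$ be bounded, and let the $\beta_i$ stay a fixed positive distance from the poles of $\Gamma(\cdot)$. Suppose that the $\beta_i$ can be split into groups, in each of which the imaginary parts are equal and the real parts have a nonnegative sum. Then, with $\tau=\Im s$,
\[
h_s(\mu)\ll(1+|\tau|)^{1/2-d/4}\min\bigl\{1,e^{|\tau|-|\Im\mu|/2}\bigr\}.
\]
\end{lemma}

\begin{proof}
We have $\sum\beta_i=s/2-d/4$. Put $\Delta=\sum|\Im\beta_i|-|\tau|/2$, so that
\[
\Delta\ge\max\{0,|\Im\mu|/2-|\tau|\}.
\]
By Stirling's formula,
\[
h_s(\mu)\ll(1+|\tau|)^{(1-\Re s)/2}e^{-\pi\Delta/2}\prod_{i=1}^n(1+|\Im\beta_i|)^{\Re\beta_i}.
\]
By the assumption on the groups, the product is at most $(1+|\tau|+\Delta)^{\Re s/2-d/4}$. Hence $h_s(\mu)\ll(1+|\tau|)^{1/2-d/4}e^{-\Delta}$.
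\end{proof}

\subsection{The Dirichlet series of norms}
Let $\eta$ be a real smooth function supported in $[-1,1]$ with integral $1$. For $L\ge2$, put
\[
\psi_{\eta,L}(x)=\int_{L(x-1)}^\infty\eta(v)\,dv,
\qquad
N_{\eta,L}(T)=\sum_{\gamma\in\Gamma}\psi_{\eta,L}\bigl(F(\gamma)/T^2\bigr).
\]
The Mellin transform of $y\mapsto\psi_{\eta,L}(y^2)$ is
\[
\Phi(s)=\frac1s\int_\R\eta(v)(1+v/L)^{s/2}\,dv .
\]
For $1\le\Re s\le d+1$ and any fixed $K\ge0$, integration by parts gives
\begin{equation}\label{eq:Phi}
\Phi(s)\ll|s|^{-1}(1+|s|/L)^{-K}.
\end{equation}

For $\Re s>d$, define
\[
D(s)=\sum_{\gamma\in\Gamma}\|z^{-1}\gamma w\|^{-s},
\qquad
D_j(s)=\int_{\mathcal S_j}h_s(\mu_\varpi)\varpi(z)\overline{\varpi(w)}\,d\varpi .
\]
By~\eqref{eq:realpart}, \eqref{eq:mass} and Lemma~\ref{lem:stirling}, these integrals converge absolutely and grow at most polynomially on vertical lines. So~\eqref{eq:pretrace} and Mellin inversion give, for all $T>0$,
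\begin{equation}\label{eq:mellin}
N_{\eta,L}(T)=\sum_{j=0}^{n-1}\frac1{2\pi i}\int_{(d+1)}D_j(s)\Phi(s)T^s\,ds .
\end{equation}
By the uniqueness of Mellin transforms, $D=D_0+\cdots+D_{n-1}$.

\begin{lemma}\label{lem:D}
The functions $D_j$ have the following properties.
\begin{itemize}
\item[(i)] For $j\ge2$, the function $D_j$ is holomorphic for $\Re s>d-nj/2$, and
\[
D_j(s)\ll|s|^{n(j-2)},\qquad d-nj/2+\eps\le\Re s\le d+1.
\]
\item[(ii)] The function $D_0+D_1$ is meromorphic for $\Re s>d-n$. It has a simple pole at $s=d$ with residue $dc_n$. All its other poles there are of the form $d-n+\rho$, where $\rho$ is a nontrivial zero of $\zeta$. Such a point is a pole whenever
\[
Z(z,n-\rho)Z(w,\rho)\ne0 .
\]
\item[(iii)] We have $D_0(s)+D_1(s)\ll1$ for $d-n+\Theta+\eps\le\Re s\le d+1$ and $|s-d|\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
In~(i), the bound~\eqref{eq:realpart} gives $\Re\beta_i\ge\eps/(2n)$. By Lemma~\ref{lem:stirling} and~\eqref{eq:mass}, the integral converges locally uniformly and
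\[
D_j(s)\ll|s|^{1/2-d/4+n(j+1)}\ll|s|^{n(j-2)}.
\]

The function $D_0$ is a constant multiple of~\eqref{eq:hu} with $u=0$. Its only pole with $\Re s>d-n$ is a simple one at $s=d$, and it satisfies the bound in~(iii) by Lemma~\ref{lem:stirling}.

To continue $D_1$, put
\[
I_c(s)=\int_{(c)}h_s(\mu(u))\,\cE(z,u)\cE(w,n-u)\,du,\qquad 2\le c\le n-2.
\]
In the strip $2\le\Re u\le n-2$, the product of the Eisenstein series is holomorphic and is $O(|u|^{2n})$ by~\eqref{eq:convex}. If $\Re s>d-n$, then the only possible pole of~\eqref{eq:hu} in this strip is $u=d-s$. Hence $D_1$ is a nonzero constant multiple of $I_{n-2}$, which is holomorphic for $\Re s>d-n+2$.

The function $I_2$ is holomorphic for $d-n<\Re s<d-2$. On the overlap of the two regions, the residue theorem gives
\begin{equation}\label{eq:residue}
I_{n-2}(s)=I_2(s)+\kappa'\,\frac{\Gamma((v-1)/2)}{\Gamma(s/2)}\cdot\frac{Z(z,n-v)Z(w,v)}{\zeta(n-v)\zeta(v)},
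\end{equation}
where $v=s-d+n$ and $\kappa'\neq0$ is a constant. This continues $D_1$ to $\Re s>d-n$. The pole of $\Gamma((v-1)/2)$ at $v=1$ is cancelled by that of $\zeta(v)$, so the poles are as stated. Since $D_0$ is the only summand of $D$ with a pole at $s=d$, the value of the residue follows from $N(T;z,w)\sim c_nT^d$. This proves~(ii).

For~(iii), we use $I_{n-2}$ when $\Re s\ge d-n+3$ and~\eqref{eq:residue} otherwise. In both integrals the arguments in~\eqref{eq:hu} stay away from the poles. Lemma~\ref{lem:stirling} applies with two groups: the first argument in the numerator has positive real part, and the other $n-1$ have equal imaginary parts and real parts with the sum
\[
\frac{n-1}{2n}\left(\Re s+c-\frac{n^2}2\right)>0.
\]
So the integrals are $O(|s|^{3/2-d/4+2n})=O(1)$.

For $|\Im s|\ge1$, the quotient of gamma functions in~\eqref{eq:residue} is $O(|s|^{-(d-n+1)/2})$. We also have the standard bound $1/\zeta(v)\ll|v|$ for $\Re v\ge\Theta+\eps$, which follows from the argument of~\cite[Section~14.2]{Tit} with $\Theta$ in place of $1/2$. In view of~\eqref{eq:convex}, the last term of~\eqref{eq:residue} is therefore $O(1)$ as well.
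\end{proof}

\subsection{Counting with a smooth cut-off}
Fix a real smooth function $\eta_0$ supported in $[-1,1]$ with
\begin{equation}\label{eq:moments}
\int_\R\eta_0(v)\,dv=1,\qquad\int_\R v^j\eta_0(v)\,dv=0\quad(1\le j\le d).
\end{equation}

\begin{lemma}\label{lem:smooth}
For $T\ge4$ and $L=T^{1/2}$,
\[
N_{\eta_0,L}(T)=c_nT^d+O\bigl(T^{d-n+\Theta+\eps}\bigr).
\]
\end{lemma}

\begin{proof}
We move the contours in~\eqref{eq:mellin}, using Lemma~\ref{lem:D} and~\eqref{eq:Phi}. For $j\ge2$, the line $\Re s=d-nj/2+\eps$ gives
\[
O\bigl(T^{d-nj/2+\eps}L^{n(j-2)}\log L\bigr)=O\bigl(T^{d-n+2\eps}\bigr).
\]
For $D_0+D_1$, we move to the line $\Re s=d-n+\Theta+\eps$, which gives $O(T^{d-n+\Theta+2\eps})$. We cross only the pole at $s=d$. Since $d/2$ is an integer, \eqref{eq:moments} shows that $\Phi(d)=1/d$, so this pole contributes $c_nT^d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}
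By Lemmas~\ref{lem:explicit} and~\ref{lem:typical}, the set $\cD_n$ contains $\SL_n(\Q)z_0$ and has full measure. Let $z\in\cD_n$ and $w\in G$, and let $T$ be large.

Choose smooth functions $\eta_-,\eta_+\ge0$ with integral $1$, supported in $[-1,0]$ and $[0,1]$, respectively. Then
\begin{equation}\label{eq:sandwich}
N_{\eta_-,T^n}(T)\le N(T;z,w)\le N_{\eta_+,T^n}(T).
\end{equation}
Put $L=T^{1/2}$ and $\varphi=\psi_{\eta_\pm,T^n}-\psi_{\eta_0,L}$. This function is smooth and supported in $[0,2]$, so $\varphi=\varphi W$. By Fourier inversion,
\begin{equation}\label{eq:difference}
N_{\eta_\pm,T^n}(T)-N_{\eta_0,L}(T)=\int_\R\widehat\varphi(\xi)\,S(\xi/T^2)\,d\xi .
\end{equation}
Differentiating $\varphi$, we find that
\[
|\widehat\varphi(\xi)|=\frac{|\widehat\eta_\pm(\xi/T^n)-\widehat\eta_0(\xi/L)|}{2\pi|\xi|}.
\]

We split the integral in~\eqref{eq:difference} into three ranges. If $|\xi|\le T^{1/4}$, then~\eqref{eq:moments} gives
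\[
\widehat\varphi(\xi)\ll T^{-n}+|\xi|^dL^{-d-1}\ll T^{-n}.
\]
By the trivial bound on $S$, this range contributes $O(T^{d-n+1/4})$.

If $T^{1/4}\le|\xi|\le T^{n+1}$, then $\widehat\varphi(\xi)\ll1/|\xi|$. By Lemma~\ref{lem:S}, this range contributes $O(T^{d-n+\eps})$.

If $|\xi|\ge T^{n+1}$, then $\widehat\varphi(\xi)\ll|\xi|^{-1}(T^n/|\xi|)^d$. This range contributes $O(1)$.

Since $\Theta\ge1/2$, the right-hand side of~\eqref{eq:difference} is $O(T^{d-n+\Theta})$. The theorem now follows from~\eqref{eq:sandwich} and Lemma~\ref{lem:smooth}.

\section{Proof of Theorem~\ref{thm:lower}}
Let $\rho$ be a nontrivial zero of $\zeta$, and put
\[
\mathcal O_\rho=\{z\in G:~Z(z,n-\rho)Z(z,\rho)\ne0\}.
\]
We first show that neither factor vanishes identically. The definition of $Z$ extends to all invertible real matrices, with $Z(cz,u)=c^{-u}Z(z,u)$ for $c>0$. For fixed nonreal $u$, Poisson summation in the last coordinate gives the Bessel series expansion of $Z$, see~\cite{Ter}, from which
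\[
Z(\diag(1,\ldots,1,y),u)=2\zeta(u)y^{-u}+O_u(y^{-1}),\qquad y\to0^+.
\]
For $u=n-\rho$ we have $\Re u>1$ and $\zeta(u)\ne0$, so the first term dominates. Thus $Z(\cdot,n-\rho)$ is not identically zero on $G$, and by~\eqref{eq:fe} neither is $Z(\cdot,\rho)$. Both are real analytic on the connected group $G$. Hence $\mathcal O_\rho$ is open, dense and of full measure.

Let $z=w\in\mathcal O_\rho$, and suppose that $E(T;z,z)\ll T^{d-n+\theta}$ with $0<\theta<\Re\rho$. Then
\[
D(s)=\frac{sc_n}{s-d}+s\int_1^\infty E(T;z,z)T^{-s-1}\,dT
\]
is holomorphic for $\Re s>d-n+\theta$, except at $s=d$. However, by Lemma~\ref{lem:D}, it has a pole at $s=d-n+\rho$. So the supposed bound fails throughout $\mathcal O_\rho$, and hence so does every stronger bound.

Given $\theta<\Theta$, we choose $\rho$ with $\Re\rho>\theta$ and obtain the second assertion. The first assertion holds on $\cD_n\cap\bigcap_\rho\mathcal O_\rho$ by the above and Theorem~\ref{thm:upper}. This set has full measure, since $\zeta$ has countably many zeros.

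\section{Comments}
The constant $n_0$ is effective but very large, and we have not tried to optimise it. Its size comes from Lemma~\ref{lem:bilinear}, where the saving has to survive repeated differencing, and from the constructions in Section~3. Our method does not reach small $n$, for which the three problems from~\cite{CDK} are not settled here.

Some condition on the centres is necessary in Theorem~\ref{thm:upper}, in view of the lower bound at the identity in~\cite{CDK}. The proof of Lemma~\ref{lem:explicit} relies on the block of rank one in~\eqref{eq:z0}. It would be interesting to know whether $\cD_n$ contains every algebraic $z$ whose entries satisfy no polynomial relations of low degree over $\Q$ beyond those implied by $\det z=1$.

\end{document}
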